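\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Classifiable $C^*$-algebras as crossed products]{The Jiang--Su algebra
and other classifiable $C^*$-algebras as crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
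We show that the Jiang--Su algebra is the crossed product of a free minimal
action of an amenable group on a one-dimensional continuum. More generally,
every unital stably finite classifiable $C^*$-algebra whose $K_0$-group is free
abelian is the crossed product of a free minimal almost finite action. No
condition is placed on $K_1$, on the trace simplex, or on the pairing between
$K_0$ and traces. The same conclusion holds for all unital stably finite
classifiable $C^*$-algebras that absorb the universal UHF algebra.
\end{abstract}

\maketitle

Call a $C^*$-algebra \emph{classifiable} if it is unital, separable, simple,
nuclear and $\mathcal Z$-stable and satisfies the UCT. Here $\mathcal Z$ is the
Jiang--Su algebra. Almost finiteness, which is due to Matui \cite{Matui} and
Kerr \cite{Kerr}, has become the main tool for proving that a crossed product
$C(X)\rtimes\Gamma$ by an amenable group is classifiable. By a recent theorem of
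Glasner and Liu \cite{GL}, it holds for all free actions of countably infinite
amenable groups on finite-dimensional compact metrizable spaces. We refer to
\cite{Gardella} for a survey.

Much less is known about the converse question: which classifiable algebras are
crossed products? Groupoid models are plentiful. Xin Li \cite{Li} found a twisted
\'etale groupoid model for every classifiable algebra. Deeley, Putnam and Strung
obtained $\mathcal Z$ from a minimal equivalence relation \cite{DPS1}, and later
treated many other projectionless algebras \cite{DPS2}. Their relations arise by
breaking orbits of a minimal homeomorphism, which removes the $K_1$-class of the
implementing unitary but also destroys the group action. Ma and Wu \cite{MW}
constructed almost elementary models for a large class of invariants, and they
exhibited obstructions to a transformation groupoid model for $\mathcal Z$. As far
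as we know, it has remained open whether $\mathcal Z$ is of the form
$C(X)\rtimes\Gamma$ at all.

We answer this question as a special case of the following theorem, in which
$\rho\colon K_0(A)\to\Aff(T(A))$ denotes the pairing with traces.

\begin{thmx}\label{A}
There is a countable torsion-free elementary amenable group $\Gamma$ with the
following property. Let $A$ be a stably finite classifiable $C^*$-algebra such that
\[
K_0(A)=\Z[1_A]\oplus G\oplus I,
\]
where $G$ is free abelian and $\rho(I)=0$. Then $A\cong C(X)\rtimes\Gamma$ for a
free minimal almost finite action of $\Gamma$ on a continuum $X$ of dimension at
most two. If $I=0$, then $X$ can be taken one-dimensional.

In particular, $\mathcal Z\cong C(X)\rtimes\Gamma$ for a free minimal uniquely
ergodic action on a one-dimensional continuum.
\end{thmx}

The groups $K_1(A)$ and $I$, the simplex $T(A)$ and the map $\rho|_G$ are
arbitrary. In particular, the theorem covers all stably finite classifiable
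algebras on whose $K_0$-group every trace takes only integer values, with the
value independent of the trace. It also covers the Effros--Shen AF algebras.

Our method has a point in common with the local large subgroupoid technique of Phillips
\cite{Phillips} and Suzuki \cite{Suzuki}, in the form worked out by Ara,
B\"onicke, Bosa and Li \cite{ABBL}. There a finite piece of an almost finite
groupoid is captured by a castle, up to a set that is small for all invariant
measures at once, and this gives control of the traces of projections in a given
algebra. We use castles and small sets to build algebras. Each step of the
construction changes the $K$-theory through an extension of dynamical systems.
Either the extension is nontrivial only over a set that is null for all invariant
measures, or it is adjusted inside the towers of a castle with small remainder.
In both cases the invariant measures do not change.

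Several ingredients are borrowed. The group is binate in the sense of
Berrick \cite{Berrick}, and we start from the point-like system of \cite{DPS1}.
Inserting continua along orbits goes back to Floyd; see \cite{DPS3}. Perturbing a
skew product by coboundaries is the conjugation method of Anosov and Katok, as used
by Glasner and Weiss \cite{GW}. Our realization of simplices is in the spirit of
Downarowicz \cite{Dow}. The main new point is a homological bookkeeping which
allows us to remove all unwanted $K$-theory without creating new classes in $K_0$.

\begin{corx}\label{B}
Let $A$ be a stably finite classifiable $C^*$-algebra. Say that $A$ is a
\emph{crossed product} if $A\cong C(X)\rtimes\Lambda$ for a free minimal action of
a countable elementary amenable group $\Lambda$ on a compact metrizable space $X$
of dimension at most two.
\begin{enumerate}
\item If $K_0(A)$ is free abelian, then $A$ is a crossed product.
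\item If $\rho(K_0(A))$ is free abelian, for instance if $K_0(A)$ is finitely
generated, then $A$ is stably isomorphic to a crossed product.
\item $A\otimes\mathcal Q$ is a crossed product, where $\mathcal Q$ is the
universal UHF algebra.
\end{enumerate}
\end{corx}

\begin{rem*}
We do not decide whether \emph{every} stably finite classifiable algebra is a
crossed product. Remark~\ref{limit} explains where the hypothesis on $K_0$ enters.
\end{rem*}

\textbf{In what follows, groups are countable and discrete, the spaces on which
they act are compact and metrizable, and cohomology is \v Cech cohomology with
integer coefficients.}

\section{Preliminaries}

We collect the published results that we use and set up two simple tools.

\subsection{Classification and crossed products}
For an action $\Gamma\curvearrowright X$, let $M(X)$ be the simplex of invariant
probability measures. We use the following facts.

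\begin{enumerate}
\item[(F1)] Two classifiable $C^*$-algebras are isomorphic if their invariants
$(K_0,[1],K_1,T,\rho)$ are isomorphic; see \cite[Theorem~A]{CGSTW} and the
references there.

\item[(F2)] A free action of an infinite elementary amenable group on a
finite-dimensional space is almost finite \cite{KN}. If it is also minimal, then
$C(X)\rtimes\Gamma$ is classifiable by \cite[Theorem~12.4]{Kerr} and \cite{Tu}, and
its trace simplex is $M(X)$.

\item[(F3)] Let $\Gamma$ be torsion-free and amenable. The Baum--Connes
isomorphism \cite{HK} gives a spectral sequence from $H_p(\Gamma;K^*(X))$ to
$K_*(C(X)\rtimes\Gamma)$, natural for inclusions of subgroups \cite{Kas}. If
$H_p(\Gamma;K^*(X))=0$ for $p\geq2$, it reduces to exact sequences
\[
0\to H_0(\Gamma;K^i(X))\to K_i(C(X)\rtimes\Gamma)\to H_1(\Gamma;K^{i+1}(X))\to0 .
\]
For $\Gamma=\Z$ this is the Pimsner--Voiculescu sequence. If $X$ is a continuum of
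dimension at most two, then $K^0(X)=\Z\oplus H^2(X)$ and $K^1(X)=H^1(X)$.

\item[(F4)] Let $s$ be a homeomorphism of a continuum $X$, and let $\mu$ be an
invariant probability measure. Suppose that $u\colon X\to\R/\Z$ and
$f\colon X\to\R$ are continuous and $u\circ s-u=f \bmod\Z$. If
$p\in K_0(C(X)\rtimes\Z)$ has Pimsner--Voiculescu boundary $[u]$, then its trace
lies in $\pm\mu(f)+\Z$, for a universal sign \cite{Exel}.

\item[(F5)] There is a minimal uniquely ergodic homeomorphism $\zeta$ of an
infinite continuum $\Omega$ with the cohomology of a point \cite{DPS1}.
\end{enumerate}

If $\Gamma$ is amenable, every $a\in\Aff(M(X))$ has the form $\mu\mapsto\mu(f)$
with $f\in C(X,\R)$. Indeed, functions of this form are dense. Replacing $f$ by a
F\o lner average makes $\|f\|$ arbitrarily close to $\sup_\mu|\mu(f)|$, so they also
form a closed subspace.

\subsection{Small boundaries and castles}
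Let $\Gamma$ be infinite and amenable. A set is \emph{null} if it has measure zero
for every $\mu\in M(X)$. The action has the \emph{small boundary property} (SBP) if
the open sets with null boundary form a basis. By compactness of $M(X)$, if closed
sets $C_n$ decrease to $C$, then
\begin{equation}\label{dini}
\sup_{\mu\in M(X)}\mu(C_n)\longrightarrow\sup_{\mu\in M(X)}\mu(C).
\end{equation}

\begin{lem}\label{sbp}
An action has the SBP if and only if, for each $\delta>0$, there are finitely many
disjoint closed sets of diameter less than $\delta$ whose union has measure greater
than $1-\delta$ for all $\mu\in M(X)$.
\end{lem}

\begin{proof}
Given the SBP, cover $X$ by finitely many small open sets with null boundaries and
remove a small neighbourhood of these boundaries, using \eqref{dini}. Conversely,
the stated condition and Tietze's theorem show that the functions $h\in C(X,\R)$
with $\sup_\mu\mu(h^{-1}(0))<\delta$ are dense. They form an open set by
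\eqref{dini}. By Baire's theorem the functions with null zero set are dense, and
this gives the SBP.
\end{proof}

A \emph{castle} is a finite family of pairs $(D,F)$, with $D\subseteq X$ and
$F\subseteq\Gamma$ finite, such that all the levels $hD$, $h\in F$, are pairwise
disjoint. The sets $D$ are the \emph{bases}, the sets $F$ are the \emph{shapes},
and the complement of the union of the levels is the \emph{remainder}. Kerr and
Szab\'o \cite[Theorem~3.13]{KS} proved the following.

\begin{enumerate}
\item[(F6)] A free action with the SBP has castles with open bases, arbitrarily
left invariant shapes, and remainder of arbitrarily small measure, uniformly over
$M(X)$.
\end{enumerate}

By \eqref{dini} we may take the bases closed instead. By Lemma~\ref{sbp} we may
then, with the shapes fixed, cut the bases into closed pieces of arbitrarily small
diameter, at an arbitrarily small further loss of measure.

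\subsection{Homology of extensions}
For a cochain complex $Q$ of $\Z\Gamma$-modules which is bounded below, put
\[
h^n(Q)=H^n\bigl(\Z\otimes^{\mathbf L}_{\Z\Gamma}Q\bigr),\qquad n\in\Z .
\]
These groups have long exact sequences and commute with direct limits. For a module
$M$ placed in degree $d$, we have $h^n=H_{d-n}(\Gamma;M)$.

\begin{defi}
The complex $Q$ is \emph{positive} if $h^n(Q)=0$ for all $n\leq0$ and $h^1(Q)$ is a
free abelian group.
\end{defi}

\begin{lem}\label{pos}
Let $0=Q_0\to Q_1\to Q_2\to\cdots$ be maps of complexes whose cones are positive.
Then every $Q_k$ is positive, and so is $\varinjlim Q_k$. In particular, $Q$ is
positive if each module $H^d(Q)$, placed in degree $d$, is positive.
\end{lem}

\begin{proof}
The long exact sequences show that $h^n(Q_k)=0$ for $n\leq0$. They also show that
$h^1(Q_k)\to h^1(Q_{k+1})$ is injective and that its cokernel embeds in a free
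abelian group. This cokernel is therefore free and the map splits, which proves
the first assertion. For the second, use the truncations of $Q$.
\end{proof}

Let $C^*(X)$ be a functorial complex computing $H^*(X)$, say the sections of the
Godement resolution. For a factor map $\pi\colon X'\to X$, let $Q(\pi)$ be the cone
of $C^*(X)\to C^*(X')$. Write $h^n(X)$ for $h^n(Q(X\to\mathrm{pt}))$. There is an
exact sequence
\begin{equation}\label{les}
\cdots\to h^n(X)\to h^n(X')\to h^n(Q(\pi))\to h^{n+1}(X)\to\cdots,
\end{equation}
and $h^n$ turns inverse limits of systems into direct limits. If $X$ is connected,
the inclusion of the lowest cohomology group gives natural maps
\[
\kappa\colon H_{1-n}(\Gamma;H^1(X))\to h^n(X).
\]
They are isomorphisms when $H^q(X)=0$ for all $q\geq2$.

\section{Crossed product models}

We first construct the group, together with systems that have trivial cohomology
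and any given simplex of invariant measures. We then describe two kinds of
extension, and finally we combine them.

\begin{lem}\label{group}
There is an infinite, torsion-free, elementary amenable, acyclic group $\Gamma$
with a free minimal action on a continuum $Y$ such that:
\begin{enumerate}
\item $Y$ has the cohomology of a point, and there is a unique invariant
probability measure $\nu$;
\item for every finite $K\subseteq\Gamma$ there are an invariant coordinate
$\omega\colon Y\to\Omega$ for $K$ and an arbitrarily fine quotient $Y\to Y_k$ such
that $\omega$ has non-atomic distribution and is $\nu$-independent of the
$Y_k$-coordinate.
\end{enumerate}
More precisely, $\Gamma=\bigcup_k\Gamma_k$ and $Y=\varprojlim Y_k$, and for each
$k$ there is a continuous $\Gamma_k$-invariant map $\omega\colon Y\to\Omega$ with
these properties.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be trivial and let $Y_0$ be a point. Given
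$\Gamma_k\curvearrowright Y_k$, let $B_k$ be the group of maps $\Z\to\Gamma_k$ that
are trivial near $-\infty$ and constant near $+\infty$. Put
\[
\Gamma_{k+1}=B_k\rtimes\langle t\rangle,\qquad Y_{k+1}=Y_k^{\Z}\times\Omega ,
\]
where $(tft^{-1})(n)=f(n+1)$. The group $B_k$ acts coordinatewise on $Y_k^\Z$ and
trivially on $\Omega$. The element $t$ acts as the product of the shift and $\zeta$.
Embed $\Gamma_k$ in $B_k$ at the coordinate $0$, and map $Y_{k+1}$ onto $Y_k$ by the
same coordinate. Let $\Gamma$ be the union and $Y$ the inverse limit.

The group $\Gamma$ is torsion-free and elementary amenable. For $h\in\Gamma_k$, let
$\psi(h)\in B_k$ be equal to $h$ at $n\geq1$ and trivial elsewhere. Then $\psi$ is a
homomorphism and $h=t\psi(h)t^{-1}\psi(h)^{-1}$. Thus $\Gamma$ is binate, and binate
groups are acyclic \cite{Berrick}.

Suppose that $\Gamma_k\curvearrowright Y_k$ is free, minimal and uniquely ergodic,
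with measure $\nu_k$. An element of $\Gamma_{k+1}\setminus B_k$ has no fixed point
in $\Omega$, and a nontrivial element of $B_k$ has none in $Y_k^\Z$. The subgroup
$\bigoplus_\Z\Gamma_k$ acts minimally on $Y_k^\Z$, with unique invariant measure
$\nu_k^\Z$, and it fixes $\Omega$. By (F5), the action of $\Gamma_{k+1}$ is therefore
free, minimal and uniquely ergodic, and its measure is a product measure. These
properties pass to the limit. Triviality of cohomology passes to products and
inverse limits. For $\omega$, take the $\Omega$-coordinate of $Y_{k+1}$.
\end{proof}

From now on $\Gamma$ is this group. It acts on functions $w$ defined on $\Gamma$ by
$(hw)(g)=w(gh)$.

For a finite-dimensional simplex $\Delta$, put $W_\Delta=Y\times\Delta^\Gamma$.
Define affine maps
\begin{align*}
\beta&\colon M(W_\Delta)\to\Delta, & \beta(\mu)&=\int w(e)\,d\mu,\\
\iota&\colon\Delta\to M(W_\Delta), & \iota(t)&=\sum_a t_a\,(\nu\times\delta_{\underline a}).
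\end{align*}
Here $a$ runs over the vertices, the $t_a$ are barycentric coordinates, and
$\underline a$ is the constant function. Note that $\beta\iota=\mathrm{id}$.

\begin{lem}\label{sweep}
Let $\alpha\colon\Delta'\to\Delta$ be affine, let $\mathcal F\subseteq C(W_\Delta)$
be finite, and let $\eta>0$. There is a continuous equivariant map
$\pi\colon W_{\Delta'}\to W_\Delta$ over $Y$ such that:
\begin{enumerate}
\item the image of every orbit is $\eta$-dense in $W_\Delta$;
\item $|\pi_*\mu(f)-\iota\alpha\beta(\mu)(f)|<\eta$ for all $f\in\mathcal F$ and
$\mu\in M(W_{\Delta'})$.
\end{enumerate}
\end{lem}

\begin{proof}
Every continuous $\Phi\colon W_{\Delta'}\to\Delta$ defines an equivariant map
$\pi_\Phi(y,w)=(y,(\Phi(gy,gw))_g)$. We first arrange (2). We may assume that the
functions in $\mathcal F$ depend only on the $Y_k$-coordinate and on $w|_K$, for a
finite set $K\subseteq\Gamma_k$. Let $\omega$ be as in Lemma~\ref{group}.

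Let $N$ be large. For $t\in\Delta$, divide $[0,1]$ into consecutive intervals
$I_a(t)$ of lengths $t_a$. For $1\leq i\leq N$, let $\psi_i(t)\in\Delta$ have
coordinates $N\,|I_a(t)\cap[\frac{i-1}N,\frac iN]|$. Then $\psi_i(t)=a$ for at least
$Nt_a-2$ indices $i$. Choose $N$ disjoint closed subsets of $\Omega$, each of measure
close to $1/N$. Choose a continuous $\Psi\colon\Omega\times\Delta\to\Delta$ that
equals $\psi_i(t)$ on the $i$-th set, and put
\[
f^\sharp(y,t)=f\bigl(y,(\Psi(\omega(gy),t))_g\bigr)\qquad(f\in\mathcal F).
\]
Since $\omega$ is $K$-invariant and independent of the $Y_k$-coordinate, we can
arrange that
\begin{equation}\label{sharp}
\Bigl|\int f^\sharp(y,t)\,d\nu(y)-\iota(t)(f)\Bigr|<\eta/4\qquad(t\in\Delta).
\end{equation}
By unique ergodicity and compactness of $\Delta$, there is a finite
$E\subseteq\Gamma$ such that $|E|^{-1}\sum_{h\in E}f^\sharp(hy,t)$ is within $\eta/4$
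of the integral in \eqref{sharp}, for all $y$ and $t$.

For a finite set $F\subseteq\Gamma$, put
\[
t_F(w)=\alpha\Bigl(\frac1{|F|}\sum_{g\in F}w(g)\Bigr),\qquad
\Phi(y,w)=\Psi(\omega(y),t_F(w)).
\]
Along a right F\o lner sequence, $t_F(hw)-t_F(w)\to0$ uniformly for each $h$. Hence
$f\circ\pi_\Phi(y,w)-f^\sharp(y,t_F(w))\to0$ uniformly. Average over $E$ and use the
invariance of $\mu$. For suitable $F$, it follows that $\mu(f\circ\pi_\Phi)$ is
within $3\eta/4$ of
\[
\int\iota(t_F(w))(f)\,d\mu=\iota\alpha\beta(\mu)(f),
\]
for every $\mu\in M(W_{\Delta'})$.

To obtain (1), choose an $\eta/2$-dense finite set of points $(y_l,w_l)$ in
$W_\Delta$, with the $y_l$ in distinct orbits. Choose a large finite set
$K'\subseteq\Gamma$ and small neighbourhoods $O_l$ of $y_l$ such that the sets $gO_l$,
$g\in K'$, are all disjoint. By a convex interpolation, change $\Phi$ over $gO_l$ so
that it equals $w_l(g)$ over a neighbourhood of $gy_l$. As $Y$ is minimal, the image
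of every orbit now comes within $\eta/2$ of each $(y_l,w_l)$. The change takes place
over a set of arbitrarily small $\nu$-measure, so (2) still holds.
\end{proof}

\begin{defi}
A $\Gamma$-space $X$ is \emph{admissible} if it is a continuum, the action is free
and minimal and has the SBP, and $H^1(X)$ is free abelian. A factor map $X'\to X$
between admissible spaces is an \emph{admissible extension} if $M(X')\to M(X)$ is
bijective and $H^1(X)\to H^1(X')$ is injective with free abelian cokernel.
\end{defi}

The inverse limit of a sequence of admissible extensions is again an admissible
extension. For the SBP this follows from Lemma~\ref{sbp}.

\begin{prop}\label{base}
For every nonempty metrizable Choquet simplex $T$ there is an admissible space $X$
with the cohomology of a point and with $M(X)\cong T$.
\end{prop}

\begin{proof}
By \cite{LL} we can write $T=\varprojlim(\Delta_k,\alpha_k)$, with
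finite-dimensional simplices and affine maps. Put $W_k=W_{\Delta_k}$ and
$M_k=M(W_k)$, and put $p_k=\iota\alpha_k\beta\colon M_{k+1}\to M_k$. Since
$\beta\iota=\mathrm{id}$, we have $\varprojlim(M_k,p_k)\cong T$. Fix metrics on all
these spaces. Using Lemma~\ref{sweep}, choose $\pi_k\colon W_{k+1}\to W_k$
inductively so that the following hold for all $m\leq k$.
\begin{enumerate}
\item[(a)] The image in $W_m$ of each orbit of $W_{k+1}$ is $1/k$-dense in the image
of $W_k$.
\item[(b)] If $r\colon M_k\to M_m$ is any composite of maps $p_i$ and $\pi_{i*}$,
then $r\pi_{k*}$ and $rp_k$ are uniformly $2^{-k}$-close.
\item[(c)] There are finitely many disjoint closed subsets of $W_k$, with images of
diameter less than $1/k$ in $W_1,\dots,W_k$, whose union has measure greater than
$1-1/k$ for every measure in $\pi_{k*}M_{k+1}$.
\end{enumerate}
Condition (b) involves finitely many uniformly continuous maps, so finitely many
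test functions suffice for it. For (c), first choose the sets so that the interior of
their union has large measure for the finitely many measures $\iota(a)$. Then add to
$\mathcal F$ a suitable function supported in this interior.

Let $X=\varprojlim(W_k,\pi_k)$. Each $W_k\to Y$ is a homotopy equivalence, so $X$ has
the cohomology of a point. The action is free because $X$ factors onto $Y$. It is
minimal by (a) and has the SBP by (c).

Finally, $M(X)=\varprojlim(M_k,\pi_{k*})$. By (b), the formulas
\[
(\mu_k)_k\mapsto\bigl(\lim_k p_m\cdots p_{k-1}\mu_k\bigr)_m,\qquad
(\lambda_k)_k\mapsto\bigl(\lim_k \pi_{m*}\cdots\pi_{(k-1)*}\lambda_k\bigr)_m
\]
define mutually inverse continuous affine maps between $M(X)$ and
$\varprojlim(M_k,p_k)$.
\end{proof}

Our first kind of extension inserts continua over a null set.

\begin{lem}\label{blow}
Let $X$ be admissible, let $C\subseteq X$ be closed and null, and let $L$ be a compact
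polyhedron. Let $P_0\subseteq X\times L$ be a closed set. Suppose that over
$X\setminus C$ it is the graph of a continuous map $\varphi_0$, and that its fibre
$L_x$ over each $x\in C$ is nonempty and connected. Let $O$ be an open neighbourhood
of $P_0$.

Then there is a closed set $P\subseteq O$, with the same fibres over $C$ and equal to
the graph of a continuous map $\varphi$ over $X\setminus C$, such that
\[
\widetilde X=\{(x,t)\in X\times L^\Gamma:\ (gx,t(g))\in P\text{ for all }g\in\Gamma\}
\]
is a continuum on which $\Gamma$ acts freely, minimally and with the SBP. Moreover,
$M(\widetilde X)\to M(X)$ is bijective.
\end{lem}

\begin{proof}
Invariant measures on $X$ have full support and no atoms. Hence every nonempty open
set meets uncountably many orbits outside $\Gamma C$.

A \emph{task} is a triple $(S,x,t)$, where $S\subseteq\Gamma$ is finite and nonempty,
$Sx\subseteq C$, and $t\in\prod_{g\in S}L_{gx}$. Choose tasks $(S_n,x_n,t_n)$ such that
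every task $(S,x,t)$ is the limit of a subsequence with $S_n=S$. For $g\in S_n$,
choose an open neighbourhood $B_{n,g}$ of $gx_n$ and a connected open neighbourhood
$N_{n,g}$ of $L_{gx_n}$. We take them within distance $1/n$ of $gx_n$ and $L_{gx_n}$,
respectively, and so that
\[
B_{n,g}\times N_{n,g}\subseteq O,\qquad\varphi_0(B_{n,g}\setminus C)\subseteq N_{n,g}.
\]
This is possible because $P_0$ is closed. Then pick points $y_n\notin\Gamma C$, in
distinct orbits, with $gy_n\in B_{n,g}$ for all $g\in S_n$.

The points $gy_n$ are distinct and accumulate only on $C$. Give them pairwise disjoint
closed neighbourhoods inside the sets $B_{n,g}\setminus C$. These form a locally finite
family in $X\setminus C$. Each $N_{n,g}$ is a path connected absolute neighbourhood
retract. So we can change $\varphi_0$ inside these neighbourhoods, keeping its values
in $N_{n,g}$, to get a continuous map $\varphi$ with $\varphi(gy_n)=t_n(g)$. Let $P$ be
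the union of the graph of $\varphi$ and $P_0\cap(C\times L)$. The changes converge to
the latter set, so $P$ is closed.

The map $\pi\colon\widetilde X\to X$ has connected fibres and is one-to-one over
$X\setminus\Gamma C$. It follows that $\widetilde X$ is a continuum, that the action is
free, and that invariant measures lift uniquely. By \eqref{dini} there are closed
subsets of $X\setminus\Gamma C$ whose measure is uniformly close to $1$. Over such a
set $\pi$ is a homeomorphism, so Lemma~\ref{sbp} gives the SBP.

Every nonempty closed invariant subset of $\widetilde X$ maps onto $X$, and so contains
$\pi^{-1}(X\setminus\Gamma C)$. For minimality it remains to see that this set is dense.
Let $(x,t)\in\widetilde X$, let $S'\subseteq\Gamma$ be finite, and put
$S=\{g\in S':gx\in C\}$. If $S$ is empty, use the continuity of $\varphi$. Otherwise,
take a subsequence of tasks converging to $(S,x,t|_S)$. Then $y_n\to x$, and
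$\varphi(gy_n)\to t(g)$ for every $g\in S'$. This holds by construction for $g\in S$
and by continuity for $g\in S'\setminus S$.
\end{proof}

We record a special case. Let $C$ be one point, let $L$ be a cube, let the fibre over
$C$ be a continuum $\Sigma\subseteq L$, and let $\varphi_0$ be constant with value in
$\Sigma$. We call the result the \emph{insertion of $\Sigma$}. The space $\widetilde X$ is
an inverse limit of spaces obtained from $X$ by replacing finitely many points of one
orbit by copies of $\Sigma$. By excision and the countable sum theorem,
\begin{equation}\label{insert}
H^q(Q(\pi))\cong\Z\Gamma\otimes\widetilde H^q(\Sigma),\qquad
\dim\widetilde X\leq\max(\dim X,\dim\Sigma).
\end{equation}

The main use of Lemma~\ref{blow} is to lower the dimension.

\begin{prop}\label{flat}
Every admissible space $X$ has an admissible extension $\pi\colon X^\flat\to X$ such
that $\dim X^\flat\leq1$ and $Q(\pi)$ is positive.
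\end{prop}

\begin{proof}
Fix $\delta>0$. By the SBP there is a closed null set $C$ such that $X\setminus C$ is a
disjoint union of nonempty open sets $U_1,\dots,U_m$ of diameter less than $\delta$.
Let $L$ be the complete graph on $\{1,\dots,m\}$, and put $\varphi_0=i$ on $U_i$. For
$x\in C$, let $L_x$ be the complete subgraph on $\{i:x\in\overline{U_i}\}$. It is
nonempty because $C$ is nowhere dense. Apply Lemma~\ref{blow} with
\[
O=\{(x,t):\ \dist(x,U_i)<\delta\text{ whenever }t_i\geq1/2\},
\]
where the $t_i$ are barycentric coordinates. Each fibre of the map
$\widetilde X\to L$, $(x,t)\mapsto t(e)$, then has image of diameter at most $3\delta$
in $X$.

We show that $\pi\colon\widetilde X\to X$ is admissible and has a positive cone. Let
$\mathcal R$ be the first higher direct image of the constant sheaf under $P\to X$. Its
stalk is $H^1(L_x)$ for $x\in C$, and zero elsewhere. The fibres of $\pi$ are products
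of connected graphs. By proper base change and the K\"unneth formula, cup products give
\[
R^0\pi_*\Z=\Z,\qquad
R^q\pi_*\Z\cong\bigoplus_{\substack{S\subseteq\Gamma\\|S|=q}}\ \bigotimes_{g\in S}g^*\mathcal R
\quad(q\geq1).
\]
Since $\Gamma$ is torsion-free, it acts freely on its nonempty finite subsets. Cohomology
of the compact space $X$ commutes with direct sums of sheaves. Thus, for $q\geq1$,
\[
H^p(X;R^q\pi_*\Z)\cong\Z\Gamma\otimes B_{p,q}
\]
for some abelian group $B_{p,q}$, and $B_{0,1}=H^0(X;\mathcal R)$.

The group $B_{0,1}$ is free abelian. Indeed, $H^1(L)\to H^1(L_x)$ is onto, so a section
of $\mathcal R$ is locally given by a class in $H^1(L)$. Evaluate it on the oriented
triangles of $L_x$, and assign the value zero to the other triangles of $L$. By
compactness this embeds $B_{0,1}$ in the group of bounded integer-valued functions on a
set. That group is free abelian by N\"obeling's theorem \cite{Nob}.

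A module $\Z\Gamma\otimes B$ placed in degree $d$ has $h^d=B$, and $h^n=0$ for $n\neq d$.
Hence each module $H^p(X;R^q\pi_*\Z)$ with $q\geq1$, placed in degree $p+q$, is positive.
The truncations of $R\pi_*\Z$ are equivariant. They exhibit $Q(\pi)$ as the limit of a
sequence whose successive cones are the complexes $R\Gamma(X;R^q\pi_*\Z)$, shifted to
start in degree $q$, for $q\geq1$. Lemma~\ref{pos} shows that $Q(\pi)$ is positive.
Furthermore, $H^1(X)\to H^1(\widetilde X)$ is injective and its cokernel embeds in
$\Z\Gamma\otimes B_{0,1}$. So the extension is admissible.

Now iterate, letting $\delta$ tend to zero fast enough. The inverse limit $X^\flat$
admits maps to graphs with arbitrarily small fibres, so $\dim X^\flat\leq1$. The cone of
$X^\flat\to X$ is positive by Lemma~\ref{pos}.
\end{proof}

The second kind of extension is used to create classes in $K_0$ and to kill classes in
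$K_1$. Fix $s\in\Gamma\setminus\{e\}$ and a set $R\ni e$ of representatives of the cosets
$\langle s\rangle g$. Let $X$ be admissible, let $J$ be a countable set, and put
$\K=(\R/\Z)^J$. For a continuous map $c\colon X\to\K$, define
\[
X_c=\{(x,z)\in X\times\K^\Gamma:\ z(sg)=z(g)+c(gx)\text{ for all }g\in\Gamma\}.
\]
This set is invariant under the diagonal action. Restricting $z$ to $R$ identifies it
with $X\times\K^R$, and $\Gamma$ acts on the fibres by affine isomorphisms. The functions
$u_j(x,z)=z(e)_j$ satisfy
\begin{equation}\label{rot}
u_j\circ s-u_j=c_j .
\end{equation}

The following lemma is where castles enter. A large tower has far more levels than it
has $s$-segments. A random perturbation can therefore be made to work for all initial
values on these segments simultaneously.

\begin{lem}\label{haar}
There is a continuous $b\colon X\to\R^J$ such that $\mu(b_j)=0$ for all $j\in J$ and
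$\mu\in M(X)$, and such that $X_{c+b}\to X$ is an admissible extension.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the closure of $\{\varphi\circ s-\varphi\}$ in the Fr\'echet space
$C(X,\R^J)$. The coordinates of its elements have integral zero for all $\mu\in M(X)$.
Let $f\in C(X)$ with $\|f\|\leq1$, let $\chi$ be a nontrivial character of $\K^R$, and let
$0<\ep<1$. Let $\mathcal U(f,\chi,\ep)$ be the set of $b\in\mathcal B$ such that
\[
\Bigl|\int f(x)\chi(z)\,d\mu\Bigr|<9\ep\qquad\text{for all }\mu\in M(X_{c+b}).
\]
The action on $X\times\K^R$ depends continuously on $b$, so this set is open.

\begin{claim*}
The set $\mathcal U(f,\chi,\ep)$ is dense in $\mathcal B$.
\end{claim*}

Assume the claim. Baire's theorem gives $b$ such that every invariant measure on
$X_{c+b}$ is the product of some $\mu\in M(X)$ with Haar measure. Conversely, all such
products are invariant. They have full support, so the action is minimal because
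$\Gamma$ is amenable. Products of small closed sets verify the condition of
Lemma~\ref{sbp}. Finally, $H^1(X\times\K^R)=H^1(X)\oplus\Z^{(R\times J)}$. This proves
the lemma.

\smallskip
\emph{Proof of the claim.} Since $c$ is arbitrary, it suffices to approximate $b=0$.
Write $\chi(z)=\prod_{g\in S}\chi_g(z(g))$ with $S\subseteq R$ finite, and put $m=|S|$.
Choose $j\in J$ and $g_0\in S$ such that the exponents $n_g\in\Z$ of the characters
$\chi_g$ in the coordinate $j$ satisfy $n_{g_0}\neq0$. We use a real function $\varphi$,
placed in the coordinate $j$. Replacing $z(g)$ by $z(g)+\varphi(gx)$ conjugates $X_c$ to
$X_{c+\varphi\circ s-\varphi}$. Given $\gamma>0$, we therefore need $\varphi$ with
$\|\varphi\circ s-\varphi\|\leq2\gamma$ such that
\[
\Theta(x,z)=f(x)\chi(z)\exp\Bigl(2\pi i\sum_{g\in S}n_g\varphi(gx)\Bigr)
\]
satisfies $|\mu(\Theta)|\leq8\ep$ for all $\mu\in M(X_c)$.

Choose $\ell\in\N$ with $2(\gamma^{-1}+1)<\ep\ell$, and put $\theta=\ep^2/(2m^2\ell)$.
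Choose $\sigma>0$ with
\begin{equation}\label{sigma}
\ell\sigma<\ep,\qquad m\sigma\log(8m/\ep)<\theta/2,\qquad4e^{-\theta/(2\sigma)}<1 .
\end{equation}
By (F6), take a castle in $X$ with closed bases whose remainder has measure less than
$\ep$ for all invariant measures, and whose shapes $F$ satisfy
\[
|F\setminus sF|\leq\sigma|F|,\qquad|\{h\in F:Sh\not\subseteq F\}|\leq\ep|F| .
\]

Consider one tower $(D,F)$. The shape is a disjoint union of at most $\sigma|F|$ maximal
\emph{segments} $\{h,sh,\dots,s^kh\}$. In particular $|F|\geq1/\sigma$. Cut each segment
into consecutive blocks of length $\ell$ and a leftover of length less than $\ell$. To
each block attach an independent random variable $U$, uniform on $[0,1]$. At the position
$i\in\{0,\dots,\ell-1\}$ of the block, put
\[
r=U\cdot\min\{1,\ \gamma i,\ \gamma(\ell-1-i)\},
\]
and put $r=0$ off the blocks. Then $|r(sh)-r(h)|\leq\gamma$ for all $h\in\Gamma$.

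Call $h\in F$ \emph{good} if $Sh\subseteq F$ and $g_0h$ is a position in a block at which
the minimum equals $1$. At most $3\ep|F|$ elements of $F$ are not good. For good $h$, put
\[
\xi_h=\exp\Bigl(2\pi i\sum_{g\in S}n_g\,r(gh)\Bigr).
\]
The points $gh$, $g\in S$, lie in different cosets of $\langle s\rangle$, so no two of them
share a block. Since $n_{g_0}\neq0$, the variable $\xi_h$ has mean zero. There are at most
$|F|/\ell$ variables $U$, and each of them affects at most $m\ell$ of the $\xi_h$. Apply
McDiarmid's bounded differences inequality \cite{McD} to real and imaginary parts. For
fixed numbers $a_h$ with $|a_h|\leq1$, it gives
\begin{equation}\label{mcd}
\mathbb P\Bigl(\Bigl|\sum_{h\text{ good}}a_h\xi_h\Bigr|\geq2\ep|F|\Bigr)\leq4e^{-\theta|F|}.
\end{equation}

We apply this to the vectors
\[
a_h(x,z)=f(hx)\prod_{g\in S}\chi_g(z(gh)),\qquad(x,z)\in X_c,\ x\in D .
\]
Along a segment, $z$ is determined by $x$ and by its value at the first point. So
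$a_h(x,z)$ is a continuous function of $x$ multiplied by $m$ numbers. These are taken
from a list of at most $m\sigma|F|$ numbers of modulus one, namely the values of the
$\chi_g$ at the first points of the segments. Cut the bases so finely that these functions
of $x$ vary by less than $\ep$ on each of them. Then all the vectors $(a_h(x,z))_h$ over
$D$ are within $2\ep$, in the supremum norm, of a set of at most
\[
(8m/\ep)^{m\sigma|F|}\leq e^{\theta|F|/2}
\]
vectors with entries of modulus at most one. By \eqref{sigma} and \eqref{mcd}, there is a
choice of $r$ such that
\begin{equation}\label{good}
\Bigl|\sum_{h\text{ good}}a_h(x,z)\,\xi_h\Bigr|\leq4\ep|F|
\qquad\text{for all }(x,z)\in X_c\text{ with }x\in D .
\end{equation}

Make such a choice in every tower. Enlarge each base $D$ to an open set $V$, keeping the
levels disjoint. Choose a continuous $\lambda\colon X\to[0,1]$ that is supported in $V$ and
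equals $1$ on $D$. Put $\varphi(hx)=\lambda(x)r(h)$ for $x\in V$ and $h\in F$, and put
$\varphi=0$ off the enlarged castle. Since $r$ vanishes at both ends of every segment, we
have $\|\varphi\circ s-\varphi\|\leq2\gamma$.

For $x\in D$ and good $h$, we have $\Theta(h(x,z))=a_h(x,z)\xi_h$. Thus \eqref{good} gives
\[
\Bigl|\sum_{h\in F}\Theta(h(x,z))\Bigr|\leq7\ep|F| .
\]
Integrating over the towers and adding the remainder, we get $|\mu(\Theta)|\leq8\ep$ for
every $\mu\in M(X_c)$.
\end{proof}

Note that $c+b$ is homotopic to $c$. Write $[c_j]\in h^1(X)$ for the image under $\kappa$
of the class of $c_j\colon X\to\R/\Z$.

\begin{lem}\label{torus}
Let $X$ be admissible. Then $h^n(X)\to h^n(X_c)$ is an isomorphism for $n<0$, and there is
an exact sequence
\[
0\to h^0(X)\to h^0(X_c)\to\Z^{(J)}\xrightarrow{\ \partial\ }h^1(X)\to h^1(X_c)\to B\to0,
\]
where $B$ is free abelian and $\partial$ sends the $j$-th generator to $\pm[c_j]$. If $c_j$
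is null-homotopic, then $s\otimes[u_j]$ defines an element of $H_1(\Gamma;H^1(X_c))$, and
its image in $\Z^{(J)}$ is the $j$-th generator, up to sign.
\end{lem}

\begin{proof}
Let $Q$ be the cone of $X_c\to X$, and let $N$ be the permutation module on
$(\Gamma/\langle s\rangle)\times J$. Since $X_c\cong X\times\K^R$, there is an exact sequence
of modules
\begin{equation}\label{ses}
0\to H^1(X)\to H^1(X_c)\to N\to0,
\end{equation}
in which the classes $[u_j]$ map to the standard generators of $N$. By the K\"unneth
formula, $H^*(X_c)$ is additively $H^*(X)\otimes\Lambda^*N$. The action is multiplicative,
so it preserves the increasing filtration by exterior degree. Hence $H^0(Q)=0$ and
$H^1(Q)=N$. For $d\geq2$, the module $H^d(Q)$ has a finite filtration with quotients
\[
H^p(X)\otimes\Lambda^qN,\qquad p+q=d,\quad q\geq1,
\]
on which $\Gamma$ acts diagonally.

Consider a nonempty finite subset of $(\Gamma/\langle s\rangle)\times J$. Its stabilizer is
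torsion-free and has a subgroup of finite index inside a conjugate of $\langle s\rangle$.
So the stabilizer is trivial or infinite cyclic. Therefore $H^p(X)\otimes\Lambda^qN$ is a
direct sum of modules induced from such subgroups, each from the abelian group $H^p(X)$.
By Shapiro's lemma, its homology vanishes in degrees at least two, and its first homology
embeds in a direct sum of copies of $H^p(X)$.

For $d\geq3$ this module, placed in degree $d$, is therefore positive. For $d=2$ we have
$p\leq1$. Then $H^p(X)$ is free abelian, and the module is again positive. By
Lemma~\ref{pos}, the cone of the map from $N$, placed in degree one, to $Q$ is positive.

Now $H_0(\Gamma;N)\cong H_1(\Gamma;N)\cong\Z^{(J)}$, and the higher homology of $N$ vanishes.
We conclude that $h^n(Q)=0$ for $n<0$, that $h^0(Q)=H_1(\Gamma;N)=\Z^{(J)}$, and that $h^1(Q)$
is free abelian. The exact sequence is then \eqref{les}. By naturality of $\kappa$, the map
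$\partial$ is induced by the connecting map of \eqref{ses}. Equation \eqref{rot} computes
this connecting map, and it also gives the last assertion.
\end{proof}

We can now realize the invariants.

\begin{thm}\label{real}
Let $T$ be a nonempty metrizable Choquet simplex, let $(a_j)_{j\in J}$ be a countable family
in $\Aff(T)$, and let $I$ and $G_1$ be countable abelian groups. There is a free minimal
action of $\Gamma$ on a continuum $X$, with $M(X)\cong T$, such that
\[
K_0(C(X)\rtimes\Gamma)=\Z[1]\oplus\bigoplus_{j\in J}\Z p_j\oplus I,\qquad
K_1(C(X)\rtimes\Gamma)\cong G_1,
\]
where the $p_j$ are free generators, $\rho(p_j)=a_j$ and $\rho(I)=0$. Moreover
$\dim X\leq2$, and $\dim X=1$ if $I=0$.
\end{thm}

\begin{proof}
Start with the space given by Proposition~\ref{base} and insert a Hawaiian earring. By
\eqref{insert}, the result $X_0$ is admissible, $H^1(X_0)=\Z\Gamma\otimes\Z^{(\N)}$, and the
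higher cohomology vanishes. Thus $h^1(X_0)=\Z^{(\N)}$, and $h^n(X_0)=0$ for $n\neq1$. We
identify $M(X_0)$ with $T$. Write $G_1=h^1(X_0)/E$, and let $J'$ be a basis of the
subgroup $E$.

For $j\in J$, choose $f_j\in C(X_0,\R)$ representing $a_j$, and put $c_j=f_j\bmod\Z$. For
$j\in J'$, choose $c_j\colon X_0\to\R/\Z$ with $[c_j]=j$. Apply Lemma~\ref{haar} with the
index set $J\sqcup J'$, and call the resulting extension $X_1$. For $j\in J$, replace $f_j$ by
$f_j+b_j$, which still represents $a_j$. By Lemma~\ref{torus}, the following hold for $k=1$.
\begin{enumerate}
\item[(i)] $h^n(X_k)=0$ for $n<0$.
\item[(ii)] $h^0(X_k)$ is free abelian on the classes $\kappa(s\otimes[u_j])$, $j\in J$.
\item[(iii)] The map $h^1(X_0)\to h^1(X_k)$ has kernel $E$ and free abelian cokernel.
\end{enumerate}

Suppose that $X_k$ is an admissible extension of $X_1$ with these properties. By
Proposition~\ref{flat} and \eqref{les}, the space $X_k^\flat$ has them as well. In particular
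\[
h^1(X_k^\flat)=G_1\oplus E_k
\]
with $E_k$ free abelian. Since $\dim X_k^\flat\leq1$, the map $\kappa$ is an isomorphism. So
every element of $h^1(X_k^\flat)$ is the class of a map $X_k^\flat\to\R/\Z$. Represent a basis
of $E_k$ by such maps, and let $X_{k+1}\to X_k^\flat$ be the corresponding extension from
Lemma~\ref{haar}. In Lemma~\ref{torus}, the map $\partial$ is now injective with image $E_k$.
Hence $X_{k+1}$ satisfies (i)--(iii), and $E_k$ maps to zero in $h^1(X_{k+1})$.

Let $X_\infty=\varprojlim X_k=\varprojlim X_k^\flat$. This is an admissible extension of $X_0$.
It is an infinite continuum of dimension at most one, and hence of dimension one. Taking direct
limits and using $\kappa$, we obtain
\begin{equation}\label{final}
H_p(\Gamma;H^1(X_\infty))=
\begin{cases}
G_1,&p=0,\\
\bigoplus_{j\in J}\Z\,(s\otimes[u_j]),&p=1,\\
0,&p\geq2.
\end{cases}
\end{equation}

If $I=0$, put $X=X_\infty$. Otherwise, choose a continuum $\Sigma$ with $\dim\Sigma\leq2$,
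$H^1(\Sigma)=0$ and $H^2(\Sigma)=I$. To construct one, write $I$ as the quotient of a countable
free abelian group by a subgroup, and choose bases of both. Exhaust the two bases by finite sets,
so that at each stage the chosen relations involve only the chosen generators. At each stage,
form a $2$-complex with one vertex, an edge for each relation and a $2$-cell for each generator,
whose coboundary map is the inclusion. Collapsing the new cells maps each complex to the previous
one, and we let $\Sigma$ be the inverse limit.

Embed $\Sigma$ in $[0,1]^5$, and let $X$ be obtained from $X_\infty$ by inserting $\Sigma$. By
\eqref{insert}, we have $\dim X\leq2$, $H^1(X)=H^1(X_\infty)$ and $H^2(X)=\Z\Gamma\otimes I$. In
both cases the action on $X$ is free and minimal, and $M(X)=T$.

As $\Gamma$ is acyclic, the module $K^0(X)=\Z\oplus(\Z\Gamma\otimes I)$ has homology $\Z\oplus I$,
concentrated in degree zero. So (F3) and \eqref{final} give $K_1(C(X)\rtimes\Gamma)\cong G_1$ and
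an exact sequence
\[
0\to\Z[1]\oplus I\to K_0(C(X)\rtimes\Gamma)\to\bigoplus_{j\in J}\Z\,(s\otimes[u_j])\to0 .
\]
The elements of $I$ come from virtual vector bundles of rank zero on $X$, so $\rho(I)=0$.

For $j\in J$, choose a class in $K_0(C(X)\rtimes\langle s\rangle)$ with Pimsner--Voiculescu
boundary $[u_j]$. Let $p_j$ be its image in $K_0(C(X)\rtimes\Gamma)$. By naturality, $p_j$ lifts
$\pm s\otimes[u_j]$. Hence the $p_j$ freely generate a complement of $\Z[1]\oplus I$. By
\eqref{rot} and (F4), after a change of sign the function $\rho(p_j)-a_j$ is integer-valued. It is
continuous on the convex set $T$, so it is constant. Subtracting a multiple of $[1]$ from $p_j$, we
get $\rho(p_j)=a_j$.
\end{proof}

The results stated at the beginning of the paper now follow.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $(g_j)_{j\in J}$ be a basis of $G$. Apply Theorem~\ref{real} to $T=T(A)$, the functions
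$a_j=\rho(g_j)$, the given group $I$, and $G_1=K_1(A)$. By (F2), the action is almost finite and
$C(X)\rtimes\Gamma$ is classifiable. Its invariant is isomorphic to that of $A$, so (F1) gives
$A\cong C(X)\rtimes\Gamma$. For $A=\mathcal Z$, the groups $G$, $I$ and $K_1(A)$ vanish and $T(A)$
is a point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
(1) Write $[1_A]=ng$, where $n\geq1$ and $g$ belongs to a basis of $K_0(A)$. Apply
Theorem~\ref{real} with $I=0$, $G_1=K_1(A)$ and $T=T(A)$, and with the functions $n\rho(g_j)$ for the
other basis elements $g_j$. Then $M_n(C(X)\rtimes\Gamma)$ has the invariant of $A$. It is the crossed
product of the product action of $\Gamma\times\Z/n$ on $X\times\Z/n$.

(2) We can write $K_0(A)=G'\oplus\ker\rho$ with $G'$ free abelian. There are an element $g$ of a
basis of $G'$ and an integer $n\geq1$ such that $\rho(g)$ is the constant function $1/n$. The order
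on $K_0(A)$ is determined by traces, so $g$ is the class of a nonzero projection
$p\in A\otimes\mathcal K$. The corner $p(A\otimes\mathcal K)p$ is stably isomorphic to $A$ and satisfies
the hypotheses of Theorem~\ref{A}.

(3) Extend $[1_A]$ to a basis of the rational vector space $K_0(A)\otimes\mathbb Q$. Apply
Theorem~\ref{real} with $I=0$, $G_1=K_1(A)$ and $T=T(A)$, and with the functions given by the other
basis elements. By (F1), $A\otimes\mathcal Q\cong(C(X)\rtimes\Gamma)\otimes\mathcal Q$. Since
$\mathcal Q$ is the crossed product of the translation action of $\bigoplus_n\Z/n$ on $\prod_n\Z/n$,
a product action gives the result.
\end{proof}

\begin{rem}\label{limit}
The dimension in the statement about $\mathcal Z$ is optimal. Since $\mathcal Z$ has no nontrivial
projections, the space must be connected, and it cannot be a point.

Freeness of $G$ is used to keep the unwanted part $E_k$ of $h^1$ free abelian. It can then be killed
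by an injective map $\partial$, and so without creating new classes in $K_0$. A group $G$ that is not
free would require solenoids in place of tori, and the unwanted classes would no longer form a free
group. Our argument does not cover that case.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABBL} P.~Ara, C.~B\"onicke, J.~Bosa and K.~Li, \emph{Strict comparison for $C^*$-algebras
arising from almost finite groupoids}, arXiv:2002.12221.

\bibitem{Berrick} A.~J.~Berrick, \emph{Universal groups, binate groups and acyclicity}, Group Theory
(Singapore, 1987), de Gruyter, 1989, 253--266.

\bibitem{CGSTW} J.~Carri\'on, J.~Gabe, C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Classifying
$*$-homomorphisms I: unital simple nuclear $C^*$-algebras}, arXiv:2307.06480.

\bibitem{DPS1} R.~J.~Deeley, I.~F.~Putnam and K.~R.~Strung, \emph{Constructing minimal homeomorphisms
on point-like spaces and a dynamical presentation of the Jiang--Su algebra}, J. Reine Angew. Math.
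742 (2018).

\bibitem{DPS3} R.~J.~Deeley, I.~F.~Putnam and K.~R.~Strung, \emph{Non-homogeneous extensions of Cantor
minimal systems}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{DPS2} R.~J.~Deeley, I.~F.~Putnam and K.~R.~Strung, \emph{Classifiable $C^*$-algebras from
minimal $\Z$-actions and their orbit-breaking subalgebras}, Math. Ann. 388 (2024).

\bibitem{Dow} T.~Downarowicz, \emph{The Choquet simplex of invariant measures for minimal flows},
Israel J. Math. 74 (1991).

\bibitem{Exel} R.~Exel, \emph{Rotation numbers for automorphisms of $C^*$-algebras}, Pacific J. Math.
127 (1987).

\bibitem{Gardella} E.~Gardella, \emph{Classifiability of crossed products}, arXiv:2610.06586.

\bibitem{GL} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable
groups}, arXiv:2609.23702.

\bibitem{GW} S.~Glasner and B.~Weiss, \emph{On the construction of minimal skew products}, Israel J.
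Math. 34 (1979).

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly
and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{Kas} G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91
(1988).

\bibitem{Kerr} D.~Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22
(2020).

\bibitem{KN} D.~Kerr and P.~Naryshkin, \emph{Elementary amenability and almost finiteness},
arXiv:2107.05273.

\bibitem{KS} D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm.
Math. Phys. 374 (2020).

\bibitem{LL} A.~J.~Lazar and J.~Lindenstrauss, \emph{Banach spaces whose duals are $L_1$ spaces and
their representing matrices}, Acta Math. 126 (1971).

\bibitem{Li} X.~Li, \emph{Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent.
Math. 219 (2020).

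\bibitem{MW} X.~Ma and J.~Wu, \emph{Almost elementary groupoid models for $C^*$-algebras},
arXiv:2407.05251.

\bibitem{Matui} H.~Matui, \emph{Homology and topological full groups of \'etale groupoids on totally
disconnected spaces}, Proc. Lond. Math. Soc. 104 (2012).

\bibitem{McD} C.~McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989,
Cambridge Univ. Press, 148--188.

\bibitem{Nob} G.~N\"obeling, \emph{Verallgemeinerung eines Satzes von Herrn E.~Specker}, Invent. Math.
6 (1968).

\bibitem{Phillips} N.~C.~Phillips, \emph{Crossed products of the Cantor set by free minimal actions of
$\Z^d$}, Comm. Math. Phys. 256 (2005).

\bibitem{Suzuki} Y.~Suzuki, \emph{Almost finiteness for general \'etale groupoids and its applications
to stable rank of crossed products}, Int. Math. Res. Not. (2020).

\bibitem{Tu} J.-L.~Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables},
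$K$-Theory 17 (1999).

\end{thebibliography}
\end{document}
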